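\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\gn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\HH}{\mathbf H}
\newcommand{\KK}{\mathbf K}
\newcommand{\bj}{\mathbf j}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sh}{\mathrm{Sh}}

\title{Torsion in the cohomology of $U(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

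\begin{document}

\begin{abstract}
We bound the integral homology of the principal congruence covers of a compact ball quotient defined by a Hermitian form of signature $(N-1,1)$. For split levels and each fixed degree $d$, the mod $\ell$ Betti numbers and the logarithm of the torsion, away from the level, are $O(\vol^{(d+o(1))/N})$, where $o(1)\to0$ as $N\to\infty$. To leading order this is the exponent found by Marshall and Shin for rational Betti numbers. The proof is unconditional and uses no trace formula.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the growth of the integral homology of arithmetic quotients of the complex ball. Let $F\neq\Q$ be a totally real field and $E/F$ a CM extension. Let $V$ be a Hermitian space over $E$ that has signature $(N-1,1)$ at one real place and is positive definite at the others. Put $G=SU(V)$. Fix an $\cO_E$-lattice $L\subset V$ and a compact open subgroup $K=\prod K_v\subset G(\A_f)$ preserving $L$, with $\Gamma=G(F)\cap K$ torsion free. For an ideal $\gn\subset\cO_F$ of norm $|\gn|$, let $\Gamma(\gn)$ be the subgroup of $\Gamma$ acting trivially on $L/\gn L$. Let $X(\gn)=\Gamma(\gn)\backslash\B$, where $\B$ is the complex ball of dimension $N-1$. We always take $\gn$ prime to a finite set of places $S$, which depends only on these data and is specified below. Then $X(\gn)$ is a compact manifold of volume $|\gn|^{N^2-1+o(1)}$.

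\begin{theorem}\label{main}
For each $d\ge0$ there is a constant $C_d$, depending only on $d$, with the following property. If all prime factors of $\gn$ split in $E$, and $k$ is a field in which $|\gn|$ is invertible, then
\[
\dim H_d(X(\gn),k)+\log\big|H_d(X(\gn),\Z[1/|\gn|])_\tors\big|\ \ll\ |\gn|^{Nd+C_dN^{2/3}}.
\]
The implied constant is independent of $\gn$ and $k$.
\end{theorem}

In terms of the volume, the exponent is $d/N+O_d(N^{-4/3})$. For the same levels, and assuming the endoscopic classification for inner forms of unitary groups, Marshall and Shin \cite{MS} proved that
\begin{equation}\label{MSbound}
\dim H^d(X(\gn),\Q)\ll_\epsilon|\gn|^{Nd+\epsilon},\qquad d<N-1.
\end{equation}
This is stronger than the prediction of Sarnak and Xue \cite{SX}. The main contribution is expected to come from theta lifts, which were studied in \cite{BMM,CM}. Under the same assumption, Dalal and Gerbelli-Gauthier \cite{DG} showed that the exponent $Nd$ is attained for certain lattices whenever $N-d$ is odd. So the term $Nd$ in Theorem \ref{main} is the correct one.

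The torsion in $H^d$ is isomorphic to the torsion in $H_{d-1}$. We therefore obtain the following.

\begin{cor}\label{exact}
If $d\ge1$ and $N\ge(2C_{d-1})^3$, then for $\gn$ as in Theorem \ref{main}
\[
\log\big|H^d(X(\gn),\Z[1/|\gn|])_\tors\big|\ll|\gn|^{N(d-1/2)}.
\]
In particular, whenever \eqref{MSbound} holds, the same bound holds for the number of generators of $H^d(X(\gn),\Z[1/|\gn|])$.
\end{cor}

Torsion classes are not seen by Matsushima's formula or by the trace formula, and much less is known about them. A triangulation bounds both terms in Theorem \ref{main} by $O(\vol)$. The conjectures of Bergeron and Venkatesh \cite{BV} predict that the logarithm of the torsion is $o(\vol)$ for these groups. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved such bounds, with a power saving for principal congruence subgroups, in degrees below the $\Q$-rank. Their method needs unipotent elements, which our lattices do not have. The mod $p$ Betti numbers in a $p$-power tower can be studied through completed cohomology \cite{CE,Sch}. Caraiani and Scholze \cite{CS} showed that torsion classes outside the middle degree of compact unitary Shimura varieties have non-generic Hecke eigenvalues, but this does not count the classes. We know of no earlier bound for these torsion groups whose exponent tends to $0$ with the dimension.

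Theorem \ref{main} falls short of a full integral form of \eqref{MSbound} in two ways. We have not removed the term $C_dN^{2/3}$, so the theorem has content only when $N$ is large in terms of $d$. It also omits the primes dividing $|\gn|$.

\subsection{Outline of the proof}

The main work is a bound for congruence subgroups of Hecke type. It holds for all primes and needs no splitting condition on $\gn$.

\begin{theorem}\label{hecke}
For each $d,r\ge0$ there is a constant $C_{d,r}$, depending only on $d$ and $r$, with the following property. Let $x\in(L/\gn L)^r$, and let $\Gamma_x\subset\Gamma$ be its stabilizer. Then, uniformly in $\gn$, $x$ and the field $k$,
\[
\dim H_d(\Gamma_x,k)+\log|H_d(\Gamma_x,\Z)_\tors|\ll|\gn|^{C_{d,r}N^{2/3}}.
\]
\end{theorem}

When $x$ is a primitive vector, $\Gamma_x$ is the analogue of $\Gamma_1(\gn)$, and the bound is $[\Gamma:\Gamma_x]^{O_d(N^{-1/3})}$.

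In Section \ref{local} we show that, at any split place $v$, the torsion cohomology in degree $d$ is a representation of $SL_N(\cO_v)$ of rank at most $d$. The notion of rank is modelled on that of Howe (see \cite{GH}) and on the Bernstein--Zelevinsky derivatives. The proof rests on Scholze's Hodge--Tate period map. Mirabolic subgroups were used in a related way by Boyer \cite{Bo1,Bo2} to study Lubin--Tate space. An irreducible representation of rank $d$ and level $\gn$ has dimension about $|\gn|^{Nd}$ at most, which accounts for the main term in Theorem \ref{main}. The trivial bound for its multiplicity is again its dimension, and Theorem \ref{hecke} replaces this by $|\gn|^{o(N)}$.

To prove Theorem \ref{hecke} we apply the Lefschetz hyperplane theorem to ample sums of special divisors. Up to errors from lower degrees, this shows that $H_d$ is carried by sub-ball quotients of bounded dimension. It is an integral form of the restriction theorems of \cite{Ve}. These subvarieties have very many components, which are permuted by the definite unitary group of the orthogonal complement. The rank condition at a fixed auxiliary prime $q$ gives linear relations among the classes of the components. As a result, all components in a ball for the $q$-adic Hecke correspondences are expressed in terms of a few of them. In Section \ref{orbits} we show that few balls cover all the components. To control torsion we keep track of the heights of the relations, and use Deligne's theory of weights to see that the errors from lower degrees are finite groups.

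\section{Notation}\label{notation}

Let $S$ contain all places above the rational primes $p$ for which one of the following holds: $p=2$; $p$ ramifies in $E$; for some $v\mid p$ the lattice $L_v$ is not self-dual or $K_v$ is not its full stabilizer. Choose two further primes $p_1\neq p_2$ that split completely in $E$, and places $q_1\mid p_1$, $q_2\mid p_2$ of $F$. Add all places above $p_1p_2$ to $S$. We enlarge $S$ once more in Section \ref{special}. For a finite place $q$ we write $K^q=\prod_{v\neq q}K_v$ and $\Gamma^q=G(F)\cap K^q$. The number of prime factors of $\gn$ is $\omega(\gn)$.

Fix $d$ and $r$. A quantity is \emph{small} if it is $O(|\gn|^{CN^{2/3}})$ with $C$ depending only on $d$ and $r$. The implied constant may depend on all the fixed data, but not on $\gn$ or on the coefficients. A sum of $O(1)$ small quantities is small. So is a product of small quantities, provided the number of factors is bounded in terms of $d$ and $r$. A set is small if its cardinality is. A vector or linear map is \emph{short} if its norm is at most $e^s$ with $s$ small.

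By Cramer's rule, the kernel of an integer matrix with at most $s$ columns and entries at most $e^s$ has a $\Z$-basis with entries at most $e^{O(s^2)}$. We also use the following variant of a lemma of Gabber (see \cite{ABFG}).

\begin{lemma}\label{gabber}
Let $s\ge1$. Let $\Lambda$ be a lattice of rank at most $s$ in a normed real vector space, whose nonzero vectors have norm at least $e^{-s}$. Let $\Lambda'$ be a subgroup such that $\Lambda'\otimes\Q$ is spanned by elements of $\Lambda'$ of norm at most $e^s$. Then $\log|(\Lambda/\Lambda')_\tors|\ll s^2$.
\end{lemma}

\begin{proof}
Choose a basis of $\Lambda'\otimes\Q$ among these elements. Every torsion class is represented in the parallelepiped they span, hence in the ball of radius $se^s$. By a volume comparison this ball contains at most $(2se^{2s}+1)^s$ points of $\Lambda$.
\end{proof}

\section{Local components of torsion cohomology}\label{local}

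\subsection{Derivatives}

Let $\cO$ be the ring of integers of a $p$-adic field, with uniformizer $\varpi$. Let $\psi$ be an additive character of conductor $\cO$. Fix $m\ge1$ and put $R=\cO/\varpi^m$. Let $H_j=SL_{N-2j}(R)$ be the subgroup of $H_0=SL_N(R)$ acting on the last $N-2j$ coordinates. Write $H_j(t)$ for its congruence subgroup of level $\varpi^t$, with $H_j(0)=H_j$.

For $1\le c\le N/2$, let $U_c\subset H_{c-1}$ be the group of matrices $1+\sum_{a\ge2c}u_aE_{a,2c-1}$. For $1\le t\le m$, the formula
\[
\xi_{c,t}(g)=\psi(\varpi^{-t}g_{2c,2c-1})
\]
defines a character of the $p$-group $U_cH_{c-1}(t)$. Let $\varepsilon_{c,t}$ be the corresponding idempotent. It has coefficients in $\Z[1/p,\mu_{p^m}]$, and we extend scalars to this ring when we apply it. For fixed $c$ these idempotents are orthogonal, because $\xi_{c,t}$ is nontrivial on $U_c\cap H_{c-1}(t-1)$. They commute with $H_c$. Hence
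\[
\varepsilon_c=\sum_{t=1}^m\varepsilon_{c,t}\qquad\text{and}\qquad e_j=\varepsilon_1\cdots\varepsilon_j
\]
are idempotents, and $e_j$ commutes with $H_j$. We put $e_0=1$. The representations killed by $e_{b+1}$ are the ones we think of as having rank at most $b$.

\begin{lemma}\label{derivative}
Let $N\ge2b+3$. Let $M$ be a finite dimensional representation of $H_0$ over an algebraically closed field of characteristic other than $p$, with $e_{b+1}M=0$. Then for $j\le b$
\[
\dim e_jM\le\sum_{j'=j}^b(2N|R|^N)^{j'-j}\dim(e_{j'}M)^{H_{j'}}.
\]
In particular, if $M\neq0$ then $M^{H_b}\neq0$.
\end{lemma}

\begin{proof}
It suffices to show that any representation $M$ of $H_j$, with $N-2j\ge3$, satisfies
\[
\dim M\le\dim M^{H_j}+2N|R|^N\dim\varepsilon_{j+1}M.
\]
We may take $j=0$. Write $M=\bigoplus_{t=1}^mM_t$, where $M_1=M^{H_0(1)}$ and, for $t\ge2$, $M_t$ is the invariant complement of $M^{H_0(t-1)}$ in $M^{H_0(t)}$.

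Put $U=U_1\cap H_0(t-1)$. The group $H_0(t-1)/H_0(t)$ is generated by $2N$ conjugates of $U$. Indeed $N$ conjugates give all elementary matrices, and for $t\ge2$ another $N-1$ give the diagonal of $\mathfrak{sl}_N$. Therefore
\[
\dim M_t/M_t^{H_0(t-1)}\le2N\dim M_t/M_t^U.
\]
The last quotient is the sum of the eigenspaces for those characters of $U_1$ modulo $\varpi^t$ that are nontrivial on $U$. There are at most $|R|^N$ of them, and all are conjugate to $\xi_{1,t}$ under $SL_{N-1}(R)$. So its dimension is at most $|R|^N\dim\varepsilon_{1,t}M$. Finally, $M_t^{H_0(t-1)}$ equals $M^{H_0}$ for $t=1$ and vanishes otherwise. Summing over $t$ finishes the proof.
\end{proof}

\subsection{The rank of the cohomology}

We shall apply the next result to subspaces of $V$ as well as to $V$. In it, $K=\prod K_u$ may be any compact open subgroup satisfying the stated conditions.

\begin{prop}\label{rank}
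Let $p$ be odd and unramified in $E$, and let $v\mid p$ be split in $E$. Suppose that $K_v=SL_N(\cO_v)$, and that $K_u$ is the stabilizer of a self-dual lattice for each nonsplit $u\mid p$. Let $\Gamma_m\subset G(F)\cap K$ be the principal congruence subgroup of level $v^m$. If $N\ge2i+2$ and $p\nmid a$, then $e_{i+1}$ kills $H^i(\Gamma_m,\Z/a)$.
\end{prop}

By the Hochschild--Serre spectral sequence, we may shrink $K$ at a place prime to $p$. Then $\Gamma_m\backslash\B$ is an $H_0$-stable connected component of a PEL Shimura variety $\Sh_m$ of neat level for the similitude group of $V$. So it suffices to treat $\Sh_m$.

We work over $\mathbb C_p$. Fix a place $w\mid v$ of $E$. We are free to choose the CM type in the PEL datum and the embedding into $\mathbb C_p$. We choose them so that the $w$-part $\cG$ of the universal $p$-divisible group has dimension one, and so that one of the two factors above each other split place $u\mid p$ is \'etale. Start from Kottwitz's smooth model \cite{Ko}, which is projective because $F\ne\Q$. Add \'etale level structures at the other split places above $p$, and a Drinfeld level structure $\phi:R^N\to\cG[\varpi^m]$, as in \cite[III.4]{HT} and \cite[\S4]{RSZ}. This gives a projective model of $\Sh_m$, on which $g\in H_0$ acts by $\phi\mapsto\phi g^{-1}$.

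Let $\bar X$ be its special fibre and $\Psi=R\Psi(\Z/a)$ the complex of nearby cycles, so that $H^i(\Sh_m,\Z/a)=H^i(\bar X,\Psi)$. For a geometric point $x$ of $\bar X$, put $W_x=\ker\phi_x$. This is a nonzero free summand of $R^N$, whose rank is the height of the formal part of $\cG_x$. We have $W_{gx}=gW_x$.

By the Serre--Tate theorem and \cite[Prop.~4.5]{Dr}, the completed local ring at a closed point $x$ is a power series ring over the deformation ring of the formal part with its level structure $\phi|_{W_x}$. So the tube of $x$ is an open polydisc over a Lubin--Tate space, and $\Psi_x$ is the cohomology of the latter \cite{Be}. This has the following consequence.
\begin{equation}\label{inertia}
\parbox{0.85\textwidth}{If $g\in H_0$ is the identity on $W_x$ and on $R^N/W_x$, then $g$ fixes $x$ and acts trivially on the cohomology of $\Psi_x$.}
\end{equation}

Let $\cL$ be a nonempty set of surjective linear forms $R^N\to R$. Define the open set
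\[
\cU_\cL=\{x\in\bar X:\lambda(W_x)=0\text{ for some }\lambda\in\cL\}.
\]
A union of sets of this form is again of this form.

\begin{lemma}\label{stein}
The relative cohomology $H^i(\bar X,\cU_\cL;\Psi)$ vanishes for $i<N-1$.
\end{lemma}

\begin{proof}
Let $Z=\bar X-\cU_\cL$, and let $\mathcal T$ be its tube in the Berkovich space of $\Sh_m$. By the self-duality of $\Psi$, the group in question is dual to $H^{2N-2-i}(Z,\Psi)$, which equals $H^{2N-2-i}(\mathcal T,\Z/a)$ by \cite{Be}. An affinoid domain of $\Sh_m$ has finite cohomology, vanishing in degrees above $N-1$ (see \cite{Be} and \cite[Theorem 7.3]{BM}). It is therefore enough to exhaust $\mathcal T$ by affinoids, each in the interior of the next.

We use the Hodge--Tate period map $z:\Sh_\infty\to\mathbb P^{N-1}$ on the Shimura variety of infinite level at $p$. It sends a point to the line $\mathrm{Lie}\,\cG\otimes C\subset T\cG\otimes_{\cO_v}C=C^N$, where $C$ is a complete algebraically closed field over which the point is defined. The map is $SL_N(F_v)$-equivariant. Call an affinoid in $\mathbb P^{N-1}$ \emph{good} if its preimage is affinoid perfectoid and is the limit of affinoids at finite level. By \cite[Theorem IV.1.1]{Sch} and \cite[Theorem 2.1.3]{CS}, good affinoids cover $\mathbb P^{N-1}$. Rational subdomains and $SL_N(F_v)$-translates of good affinoids are good. So small polydiscs about a rational point are good. Expanding them by diagonal matrices, we see that the polydisc $\{|\lambda(z)|\ge\epsilon\|z\|\}$ is good for every primitive form $\lambda$ over $\cO_v$ and every $\epsilon=|\varpi|^s$ with $s\ge0$.

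A form $\lambda:T\cG\to\cO_v$ satisfies $\lambda(z)=0$ if and only if it kills the Tate module of the formal part. Indeed, if $\lambda(z)=0$ then $\lambda$ comes from a homomorphism $\cG\to F_v/\cO_v$ by \cite[Theorem B]{SW}, and the converse is clear. Let $\widetilde\cL$ be the compact set of all lifts of elements of $\cL$ to $\cO_v$. It follows that the preimage of $\mathcal T$ is the locus where $\lambda(z)\neq0$ for all $\lambda\in\widetilde\cL$. This locus is exhausted by the preimages of the sets
\[
\{z:|\lambda(z)|\ge\epsilon\|z\|\text{ for all }\lambda\in\widetilde\cL\}.
\]
Each of these is defined by finitely many $\lambda$, so it is a rational subdomain of a good polydisc. Its preimage is stable under the level subgroup of $\Sh_m$. As a finite quotient of an affinoid is affinoid, the preimage descends to an affinoid in $\Sh_m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rank}]
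Let $A_s$ be an intersection of $s$ sets of the form $\cU_\cL$, and let $\cU$ be another such set. We claim that $H^i(A_s,A_s\cap\cU;\Psi)=0$ for $i<N-1-s$. For $s=0$ this is Lemma \ref{stein}. If $A_{s+1}=A_s\cap\cU'$, excision gives
\[
H^i(A_{s+1},A_{s+1}\cap\cU)=H^i(A_s\cap(\cU\cup\cU'),A_s\cap\cU).
\]
In the sequence of a triple this group lies between $H^i(A_s,A_s\cap\cU)$ and $H^{i+1}(A_s,A_s\cap(\cU\cup\cU'))$, and the claim follows by induction. Put $j=i+1$. The claim shows that $H^i(\bar X,\Psi)$ injects into $H^i(A,\Psi)$ whenever $A$ is an intersection of $N-j$ sets $\cU_\cL$.

The idempotent $e_j$ is a sum of products $\varepsilon_{1,t_1}\cdots\varepsilon_{j,t_j}$. A nonzero product has $t_1\ge\dots\ge t_j$. It is the idempotent of a character $\chi$ of the $p$-group $J=\prod_cU_cH_{c-1}(t_c)$ extending the $\xi_{c,t_c}$. The submodule
\[
D=\{y\in R^N:\ \varpi^{t_c}\mid y_{2c-1}\text{ for }c\le j,\ \ \varpi\mid y_h\text{ for }h>2j\}
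\]
is stable under $J$. Let $A=\{x:W_x\subset D\}$. As $W_x$ is a free summand, a coordinate is divisible by $\varpi^t$ on $W_x$ exactly when it is congruent modulo $\varpi^t$ to a form that kills $W_x$. So $A$ is an intersection of $N-j$ sets $\cU_\cL$. It remains to show that $\chi$ does not occur in $H^i(A,\Psi)$. Push $\Psi$ forward to $A/J$. By \eqref{inertia}, it suffices to find for each closed point $x\in A$ an element $g\in J$ as in \eqref{inertia} with $\chi(g)\neq1$.

Since $W_x$ contains a primitive vector, there is a least $c\le j$ such that the coordinate $y_{2c}$ is not divisible by $\varpi^{t_c}$ on $W_x$. Choose $y\in W_x$ with $\psi(\varpi^{-t_c}y_{2c})\neq1$. For $b<c$, the coordinates with indices $2b-1$ and $2b$ are divisible by $\varpi^{t_b}$ on $W_x$. Hence the projection to the coordinates of index at least $2c-1$ maps $W_x$ isomorphically onto a free summand. So there is a form $\lambda$ in these coordinates that kills $W_x$ and is congruent to the coordinate of index $2c-1$ modulo $\varpi^{t_c}$.

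Take $g=1+y\otimes\lambda$. Write $y=y^{(1)}+\dots+y^{(c)}$, where for $b<c$ the vector $y^{(b)}$ is supported on the indices $2b-1$ and $2b$, and $y^{(c)}$ is supported on the remaining ones. Then $g=\prod_b(1+y^{(b)}\otimes\lambda)$. For $b<c$ the $b$-th factor lies in $H_{b-1}(t_b)$, where $\chi$ is trivial. The last factor lies in $U_cH_{c-1}(t_c)$, and $\chi$ takes the value $\psi(\varpi^{-t_c}y_{2c})\neq1$ on it.
\end{proof}

\section{Application of the Lefschetz theorem}\label{special}

We now begin the proof of Theorem \ref{hecke}. Let $M=\Z[(L/\gn L)^r]$ be the permutation module. By Shapiro's lemma, $H_i(\Gamma_x,\Z)$ is a direct summand of $H_i(\Gamma,M)$, and likewise with other coefficients. So it suffices to show, for $i\le d$ and all primes $\ell$, that $\dim H_i(\Gamma,M/\ell)$ is small and that the logarithm of the exponent of $H_i(\Gamma,M)_\tors$ is small. By the Hochschild--Serre spectral sequence and the transfer, both statements follow from the same statements for a fixed normal subgroup of finite index.

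In Sections \ref{special}--\ref{summing} we therefore assume that $K_{q_1}$ and $K_{q_2}$ are the principal congruence subgroups of levels $q_1$ and $q_2$. Then $\Gamma$ is neat. Put $X=\Gamma\backslash\B$. For a vector $y\in V$ of totally positive length, let $\B_y\subset\B$ be the hyperplane orthogonal to $y$. Its image in $X$ is a divisor.

\begin{lemma}\label{ample}
There is an effective ample divisor on $X$ supported on the images of finitely many $\B_{\gamma y}$ with $\gamma\in\Gamma^{q_1}$.
\end{lemma}

\begin{proof}
Consider the real harmonic $(1,1)$-forms on $\B$ that are invariant under $\Gamma^{q_1}\cap K'$ for some compact open $K'\subset G(F_{q_1})$. Complete this space for the mean square norm. The group $\Gamma^{q_1}$ acts on it by isometries. Let $\alpha$ represent the class of the image of $\B_y$ in $X$, and let $\eta$ be the point of least norm in the closed convex hull of $\Gamma^{q_1}\alpha$. Then $\eta$ is fixed by $\Gamma^{q_1}$.

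Averaging over $\Gamma$ projects onto the finite dimensional space $H^{1,1}(X,\R)$, so $\eta$ is a smooth form. By strong approximation $\Gamma^{q_1}$ is dense in $SU(N-1,1)$. Hence $\eta=c\omega$, where $\omega$ is the K\"ahler form. The mean of $\alpha\wedge\omega^{N-2}$ is positive and is constant on the convex hull, so $c>0$. The K\"ahler cone is open, so the $\Gamma$-average of some rational convex combination of translates of $\alpha$ is a K\"ahler class. A multiple of this class is represented by a divisor of the required kind.
\end{proof}

Choose $y_1,\dots,y_N\in L$ of totally positive length that form a basis of $L/q_2L$. Let $D_1,\dots,D_N$ be the ample divisors given by the lemma. For any $\gamma_i\in\Gamma^{q_1}$, the vectors $\gamma_iy_i$ are still a basis modulo $q_2$, and hence a basis of $V$. Therefore $D_1\cap\dots\cap D_N=\emptyset$.

The preimage of $\bigcup D_i$ in $\B$ is a locally finite union of hyperplanes. A \emph{flat} is a nonempty intersection of some of them, and we include $\B$ itself. There are finitely many $\Gamma$-orbits of flats, and of nested pairs of flats. A flat $Y$ is the ball of a subspace $V_Y\subset V$ of some signature $(N_Y-1,1)$. By neatness, its stabilizer $\Gamma_Y$ acts trivially on $V_Y^\perp$, so $\Gamma_Y=\Gamma\cap SU(V_Y)$. We call $Y$ \emph{low} if $N_Y\le2d+2$.

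Put $L_Y=L\cap V_Y$ and $M_Y=\Z[(L_Y/\gn L_Y)^r]$. For a ring $A$ write
\[
\HH_i(Y,A)=H_i(\Gamma_Y,M_Y\otimes A),\qquad\HH_i(Y)=\HH_i(Y,\Z).
\]
For flats $Z\subset Y$, the space $T=V_Y\cap V_Z^\perp$ is totally definite. Put $L_T=L\cap T$. We add to $S$ the places dividing any of the indices $[L_Y:L_Z\oplus L_T]$. Then
\[
M_Y=M_Z\otimes\Z[\Omega_{Z/Y}],\qquad\Omega_{Z/Y}=(L_T/\gn L_T)^r,
\]
and $\Gamma_Z$ acts trivially on the second factor. The inclusion $Z\subset Y$ thus gives a map
\begin{equation}\label{push}
\HH_i(Z,A)\otimes\Z[\Omega_{Z/Y}]\to\HH_i(Y,A).
\end{equation}
Note that $|\Omega_{Z/Y}|=|\gn|^{2r\dim T}$.

\begin{lemma}\label{ss}
Let $Y$ be a flat that is not low. There is a spectral sequence
\[
E^1_{a,b}=\bigoplus_{(Z_0,\dots,Z_a)}\HH_b(Z,A)\otimes\Z[\Omega_{Z/Y}],\qquad Z=Z_0\cap\dots\cap Z_a,
\]
which converges to $\HH_{a+b}(Y,A)$ in total degree at most $d$. The sum is over the finitely many $\Gamma_Y$-orbits of tuples of flats of codimension one in $Y$ with nonempty intersection. If $A=\Z$, then $E^2_{a,b}$ is finite for $a\ge1$ and $a+b\le d$, and $E^2_{0,b}\otimes\Q=\HH_b(Y)\otimes\Q$ for $b\le d$.
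\end{lemma}

\begin{proof}
Let $D$ be the image in $X_Y=\Gamma_Y\backslash Y$ of the flats of codimension one in $Y$. Some $D_i$ does not contain the image of $X_Y$. Its pullback to $X_Y$ is an effective ample divisor supported in $D$. Hence $X_Y-D$ is smooth and affine. By the Andreotti--Frankel theorem and duality, $H_i(X_Y,D)$ vanishes for $i<N_Y-1$ with any local coefficients. As $N_Y-1\ge d+2$, the spaces $D$ and $X_Y$ have the same homology in degrees at most $d$.

We take the Mayer--Vietoris spectral sequence of $D$, formed from the fibre powers of its normalization. These are disjoint unions of the smooth projective varieties $\Gamma_Z\backslash Z$. Homology with coefficients in $M_Y$ is the homology of a finite \'etale cover. So by \cite[\S8.1]{De} the spectral sequence degenerates rationally at $E^2$, and $E^2_{a,b}\otimes\Q$ is the graded piece of weight $-b$ in the abutment. In degree $i\le d$ the abutment is $\HH_i(Y)\otimes\Q$, which is pure of weight $-i$.
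\end{proof}

\section{Bounding the contribution of a single flat}\label{single}

When $Z$ has large codimension in $Y$, the set $\Omega_{Z/Y}$ is not small. We now show that \eqref{push} factors through a small quotient of $\Z[\Omega_{Z/Y}]$.

\begin{prop}\label{relations}
Let $Z\subset Y$ be flats with $Y$ not low. Let $\Omega=\Omega_{Z/Y}$ and $p\in\{p_1,p_2\}$. There is a subgroup $\cR\subset\Z[\Omega]$ with the following properties.
\begin{enumerate}
\item For $i\le d$, the map \eqref{push} vanishes on $\HH_i(Z,A)\otimes\cR$ if $A=\Z/a$ with $p\nmid a$, or if $A=\Z[1/p]$.
\item The group $\Z[\Omega]/\cR$ has a small generating set.
\item There are a small subset $\Sigma\subset\Omega$, an integer $\nu\ge1$ with $\log\nu$ small, and a homomorphism $\rho:\Z[\Omega]\to\Z[\Sigma]$, short for the $\ell^1$ norms, such that $\rho(u)\equiv\nu u\pmod\cR$ for all $u$.
\end{enumerate}
\end{prop}

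Let $q\in\{q_1,q_2\}$ lie above $p$, so that $F_q=\Q_p$. For $g\in SL_j(\Q_p)$, let $\|g\|$ be the largest absolute value of an entry of $g$ or $g^{-1}$. Let $T=V_Y\cap V_Z^\perp$ and $j=\dim T$. The group $\Delta=SU(T)(F)\cap K^q$ is a cocompact lattice in $SU(T)(F_q)=SL_j(\Q_p)$, and it acts on $\Omega$. We need the following covering result, which is proved in Section \ref{orbits}.

\begin{prop}\label{cover}
There are a small subset $\Sigma_0\subset\Omega$ and an integer $\mu\ge0$ with $p^\mu\ll|\gn|^{16N^{-1/3}}$ such that every point of $\Omega$ has the form $\delta^{-1}y$ with $y\in\Sigma_0$, $\delta\in\Delta$ and $\|\delta\|\le p^\mu$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{relations}]
Identify $SU(V_Y)(F_q)$ with $SL_{N_Y}(\Q_p)$. After increasing $\mu$ by $O(1)$, we may measure $\|\delta\|$ in this larger group. Put $\KK=SL_{N_Y}(\Z_p)$, with principal congruence subgroups $\KK(t)$. Choose $m_0\ge1$ with $\KK(m_0)\subset K_q$, and put $m=2\mu+m_0$. Let $\Gamma_Y^q=SU(V_Y)(F)\cap K^q$. For $p\nmid a$ and $i\le d$ define
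\[
\cH=\varinjlim_t H^i\big(\Gamma_Y^q\cap\KK(t),\Hom(M_Y,\Z/a)\big).
\]
The group $\Gamma_Y^q$ acts on $\cH$ by conjugation. It is dense in $SL_{N_Y}(\Q_p)$, and the action extends to a smooth action of that group. Because $K_q$ and the $\KK(t)$ are pro-$p$, the $t$-th term of the limit is $\cH^{\KK(t)}$, and $H^i(\Gamma_Y,\Hom(M_Y,\Z/a))$ embeds in $\cH^{\KK(m_0)}$.

\emph{Step 1: relations in $\Z[\KK]$.} Let
\[
\Xi_0=SL_{N_Y}(\Z/p^m)/SL_{N_Y-2d}(\Z/p^m),\qquad\Xi=\Xi_0\times\KK/\KK(1).
\]
We have $|\Xi|\ll p^{4dNm}$. We claim that any $\alpha\in\Z[\KK]$ which kills $\Z[\Xi]$ also kills $\cH^{\KK(m)}$.

By Shapiro's lemma, $\cH^{\KK(m)}$ is a sum of groups to which Proposition \ref{rank} applies. So it is killed by $e_{d+1}$. By Lemma \ref{derivative}, each of its irreducible constituents over $\overline\F_\ell$, for $\ell\mid a$, is a quotient of $\overline\F_\ell[\Xi_0]$. The ring $\Z_\ell[\KK(1)/\KK(m)]$ is a product of matrix algebras over discrete valuation rings. It follows that every factor which acts nontrivially on $\cH^{\KK(m)}$ acts faithfully on $\Z_\ell[\Xi_0]$. Now write $\alpha=\sum g\alpha_g$, where $g$ runs over representatives for $\KK/\KK(1)$ and $\alpha_g\in\Z[\KK(1)]$. Each $\alpha_g$ kills $\Z[\Xi_0]$, and hence kills $\cH^{\KK(m)}$. This proves the claim.

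\emph{Step 2: relations in $\Z[\Delta]$.} By the Cartan decomposition, the set $\{\|g\|\le p^\mu\}$ is a union of $O((\mu+1)^N)$ double cosets $\KK\tau\KK(m_0)$. Let $\Delta_\mu$ be its intersection with $\Delta$. For each $\delta\in\Delta_\mu$ fix a factorization $\delta\in g_\delta\tau_\delta\KK(m_0)$ with $g_\delta\in\KK$. Define
\[
\beta:\Z[\Delta_\mu]\to\bigoplus_\tau\mathrm{End}(\Z[\Xi])=\Z^s
\]
by placing the permutation matrix of $g_\delta$ in the summand $\tau_\delta$. Each $\beta(\delta)$ has entries $0$ or $1$. The number
\[
s\ll(\mu+1)^Np^{16dN\mu}\ll|\gn|^{256dN^{2/3}+1}
\]
is small. If $f\in\cH^{\KK(m_0)}$, then $\tau f\in\cH^{\KK(m)}$ and $\delta f=g_\delta\tau_\delta f$. By Step 1, $\ker\beta$ kills $\cH^{\KK(m_0)}$.

\emph{Step 3: the group $\cR$.} By Proposition \ref{cover}, the map $\Z[\Delta_\mu]\otimes\Z[\Sigma_0]\to\Z[\Omega]$ given by $\delta\otimes y\mapsto\delta^{-1}y$ is surjective. Let $\cR$ be the image of $\ker\beta\otimes\Z[\Sigma_0]$. It does not depend on $a$ or $i$. The quotient $\Z[\Omega]/\cR$ is generated by $s|\Sigma_0|$ elements, which gives (2).

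For (3), choose $\delta_1,\dots,\delta_h$ so that the $\beta(\delta_c)$ form a maximal independent family. Let $\nu$ be the absolute value of a nonzero $h\times h$ minor of this family. By Cramer's rule, $\nu\beta(\delta)=\sum_cn_c(\delta)\beta(\delta_c)$ with integers $n_c(\delta)$, and $\nu,|n_c(\delta)|\le s!$. Put $\Sigma=\{\delta_c^{-1}y:c\le h,\ y\in\Sigma_0\}$. Write each $x\in\Omega$ as $\delta^{-1}y$ in one way, and set $\rho(x)=\sum_cn_c(\delta)\,\delta_c^{-1}y$.

It remains to prove (1). Let $f\in H^i(\Gamma_Y,\Hom(M_Y,\Z/a))$. Its restriction to $\Gamma_Z$ is a function
\[
\varphi:\Omega\to H^i(\Gamma_Z,\Hom(M_Z,\Z/a)).
\]
The target embeds in the limit of the cohomology of the groups $\Gamma_Z\cap\KK(t)$, since these have $p$-power index in $\Gamma_Z$. The group $\Delta$ centralizes $\Gamma_Z$ and acts trivially on $M_Z$. So in this limit $\delta f$ restricts to the function $x\mapsto\varphi(\delta^{-1}x)$. By Step 2, $\varphi$ vanishes on $\cR$. Duality gives (1) for $A=\Z/a$. As $a$ is an arbitrary integer prime to $p$ and $\HH_i(Y)$ is finitely generated, the case $A=\Z[1/p]$ follows.
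\end{proof}

\section{Summing over flats}\label{summing}

Theorem \ref{hecke} follows from the two propositions of this section, applied to $Y=\B$.

\subsection{Betti numbers}

\begin{prop}\label{betti}
For every flat $Y$, every $i\le d$ and every prime $\ell$, the dimension of $\HH_i(Y,\F_\ell)$ is small.
\end{prop}

\begin{proof}
If $Y$ is low then $M_Y$ has small rank, and the claim is clear. In general we use induction on $i$.

For each flat $Z$ we choose a subspace $\mathcal E(Z)\subset\HH_i(Z,\F_\ell)$. If $Z$ is low it is the whole space. Otherwise it is a complement to the image of $E^1_{0,i}$ in the spectral sequence of Lemma \ref{ss} for $Z$. In the second case
\[
\dim\mathcal E(Z)\le\sum_{a=1}^i\dim E^1_{a,i-a}.
\]
The terms on the right involve homology of degree less than $i$, for flats of codimension at most $d+1$ in $Z$. So $\dim\mathcal E(Z)$ is small by induction.

By construction, $\HH_i(Y,\F_\ell)$ is the sum of the images of $\mathcal E(Z)\otimes\Z[\Omega_{Z/Y}]$ for $O(1)$ flats $Z\subset Y$. Apply Proposition \ref{relations} with $p\neq\ell$. By parts (1) and (2), each image has small dimension.
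\end{proof}

\subsection{Torsion}

Choose a $\Gamma$-invariant triangulation of $\B$ in which all flats are subcomplexes. For a low flat $Z$, the complex $C_*(Z)\otimes_{\Gamma_Z}M_Z$ has a natural basis. It has small rank, and its boundary maps have bounded entries. So its group $\mathcal Z_i(Z)$ of $i$-cycles has a basis that is short for the $\ell^1$ norm. For any flat $Y$ put
\[
P_i(Y)=\bigoplus_Z\mathcal Z_i(Z)\otimes\Z[\Omega_{Z/Y}],
\]
where $Z$ runs over representatives for the $\Gamma_Y$-orbits of low flats in $Y$. We give $P_i(Y)$ the $\ell^1$ norm. There is a natural map $\pi:P_i(Y)\to\HH_i(Y)$.

The summand for $Z$ is the group of cycles in $C_i(Z)\otimes_{\Gamma_Z}M_Y$. So any $\gamma\in\Gamma_Y$ with $\gamma Z'\subset Z$ induces a map $\gamma_*$ between the summands for $Z'$ and $Z$, of norm at most $1$. Let $R_i(Y)\subset P_i(Y)$ be generated by the boundaries in each summand and by all elements $u-\gamma_*u$. It lies in $\ker\pi$ and is generated by short vectors.

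\begin{lemma}\label{presentation}
For $i\le d$, the map $\pi$ induces an isomorphism $(P_i(Y)/R_i(Y))\otimes\Q\simeq\HH_i(Y)\otimes\Q$.
\end{lemma}

\begin{proof}
The group $P_i(Y)/R_i(Y)$ is the colimit of the groups $H_i(\Gamma_Z,M_Y)$ over the low flats $Z\subset Y$ and the maps $\gamma_*$. This proves the lemma when $Y$ is low.

Otherwise we use induction on $\dim Y$. The inverse isomorphisms for the flats of codimension one give a map $E^1_{0,i}\otimes\Q\to(P_i(Y)/R_i(Y))\otimes\Q$. It is surjective, since every low flat in $Y$ lies in a flat of codimension one. It kills the image of $E^1_{1,i}$, by the lemma for the flats $Z_0\cap Z_1$. The induced surjection from $E^2_{0,i}\otimes\Q$ becomes an isomorphism when composed with $\pi$, by Lemma \ref{ss}. So $\pi$ is an isomorphism too.
\end{proof}

Give $\HH_i(Y)\otimes\R$ the quotient norm from $P_i(Y)\otimes\R$. Then $\HH_i(Y)\otimes\Q$ is spanned by short integral classes. We give direct sums the $\ell^1$ norm. The maps \eqref{push} and their $\Gamma$-translates then have norm at most $1$, so the differentials $d^1$ in Lemma \ref{ss} have bounded norm.

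\begin{prop}\label{torsion}
For every flat $Y$ and every $i\le d$ there is a small $s$ such that
\begin{enumerate}
\item $|\HH_i(Y)_\tors|\le e^s$;
\item every element of infinite order in $\HH_i(Y)$ has norm at least $e^{-s}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $i$, treating all flats together. Write $P=P_i(Y)$ and $R=R_i(Y)$.

\emph{Step 1: the cokernel of $\pi$.} Consider the integral spectral sequence of Lemma \ref{ss} for any flat that is not low, and let $1\le a\le i$. The group $E^2_{a,i-a}$ is finite. It therefore lies in the torsion of the cokernel of
\[
d^1:E^1_{a+1,i-a}\to E^1_{a,i-a}.
\]
The target has small rank by Proposition \ref{betti}, and it satisfies (1) and (2) by induction. The image is spanned rationally by short elements. By Lemma \ref{gabber}, $\log|E^2_{a,i-a}|$ is small. So the image of $E^1_{0,i}$ in the abutment has index with small logarithm.

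Applying this to $Y$ and then to its subflats in turn, we find that $\mathrm{coker}\,\pi$ is killed by an integer $\nu_1\ge1$ with $\log\nu_1$ small.

\emph{Step 2: a small presentation.} Fix $p\in\{p_1,p_2\}$. If $Y$ is low, put $P^0=P$, $\nu=1$ and $\rho=1$. Otherwise apply Proposition \ref{relations} to each of the $O(1)$ flats $Z$ in the definition of $P$, and rescale so that $\nu$ is the same for all of them. In both cases we get a subgroup $P^0=\bigoplus\mathcal Z_i(Z)\otimes\Z[\Sigma_Z]$ of $P$, which involves only a small number of coordinates. We also get a short map $\rho:P\to P^0$ such that $\pi\rho=\nu\pi$ after inverting $p$.

Let $R^0\subset P^0$ be generated by $\rho(R)$ and $(\rho-\nu)P^0$. It is generated by short vectors, and it maps to zero in $\HH_i(Y)[1/p]$. Conversely, suppose $u\in P^0\otimes\Q$ lies in the kernel of $\pi$. Then $u\in R\otimes\Q$ by Lemma \ref{presentation}, and so
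\[
\nu u=\rho(u)-(\rho-\nu)u\in R^0\otimes\Q.
\]
It follows that
\[
(P^0/R^0)[1/p]\to\HH_i(Y)[1/p]
\]
has finite kernel, and that its cokernel is killed by $\nu\nu_1$. By Lemma \ref{gabber}, the order $\nu_2$ of the torsion of $P^0/R^0$ has small logarithm. Hence $\nu\nu_1\nu_2$ kills the prime-to-$p$ torsion of $\HH_i(Y)$.

Using both $p_1$ and $p_2$, we see that the exponent of $\HH_i(Y)_\tors$ has small logarithm. This group has a small generating set by Proposition \ref{betti}. This proves (1).

\emph{Step 3: the lower bound.} By Cramer's rule there are short integral linear forms $\lambda$ on $P^0$ whose common kernel in $P^0\otimes\Q$ is $R^0\otimes\Q$. Each $\lambda\rho$ is a short integral form on $P$ that vanishes on $R$. It descends to a short form on $\HH_i(Y)\otimes\R$, which takes values in $\nu_1^{-1}\Z$ on $\HH_i(Y)$. If all the $\lambda\rho$ vanish at $u\in P\otimes\Q$, then $\rho(u)\in R^0\otimes\Q$, and so $\nu\pi(u)=0$. Thus on each class of infinite order, one of these short forms has absolute value at least $\nu_1^{-1}$. This proves (2).
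\end{proof}

\section{Principal congruence subgroups}\label{principal}

We now deduce Theorem \ref{main}. We return to the original $\Gamma$ and take $r=2d$. If $N\le2d+2$, the number of cells of $X(\gn)$ is small, and the theorem follows from Lemma \ref{gabber}. So assume $N\ge2d+3$. By strong approximation,
\[
G_\gn=\Gamma/\Gamma(\gn)=\prod_{v\mid\gn}SL_N(R_v),\qquad R_v=\cO_v/\gn\cO_v.
\]
Let $e_{v,j}$ and $H_{v,j}$ be the objects of Section \ref{local} for $R_v$. For a tuple $\bj=(j_v)_{v\mid\gn}$ with $0\le j_v\le d$, put
\[
e_\bj=\prod_ve_{v,j_v},\qquad H_\bj=\prod_vH_{v,j_v},\qquad w(\bj)=\prod_v|R_v|^{Nj_v}.
\]
The $v$-part of $L/\gn L$ is the sum of $R_v^N$ and its dual. So the preimage $\Gamma_\bj\subset\Gamma$ of $H_\bj$ is the stabilizer of a point of $(L/\gn L)^{2d}$, and Theorem \ref{hecke} applies to it.

\subsection{Betti numbers}

We may assume that $k=\overline\F_\ell$ with $\ell\nmid|\gn|$. Put $\cH^b=H^b(\Gamma(\gn),k)$. By Proposition \ref{rank}, $e_{v,b+1}\cH^b=0$ for all $v\mid\gn$ and $b\le d$.

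We first note that any representation $W$ of $H_\bj$ over $k$ satisfies
\begin{equation}\label{finitegroup}
\dim H^a(H_\bj,W)\ll(1+\omega(\gn))^a\dim W\qquad(a\le d+1).
\end{equation}
To see this, restrict to a Sylow $\ell$-subgroup. Its factor at $v$ embeds in $GL_N$ of the residue field, where it is monomial over the algebraic closure. So the Sylow subgroup has a subnormal series with $O(\omega(\gn))$ cyclic quotients. For a cyclic group every $H^a$ has dimension at most $\dim W$, and \eqref{finitegroup} follows from the Hochschild--Serre spectral sequence.

\begin{lemma}\label{induction}
For $b\le d$ and all $\bj$, the quantity $|\gn|^{-Nb}w(\bj)\dim e_\bj\cH^b$ is small.
\end{lemma}

\begin{proof}
We use induction on $b$. If some $j_v>b$, then $e_\bj\cH^b=0$. Otherwise, Lemma \ref{derivative} applied at each $v$ in turn gives
\[
w(\bj)\dim e_\bj\cH^b\le(2N)^{d\omega(\gn)}\sum_{\bj'}w(\bj')\dim(e_{\bj'}\cH^b)^{H_{\bj'}},
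\]
where $j_v\le j_v'\le b$. The first factor and the number of terms are $O(|\gn|)$, so we need only bound one term.

The idempotent $e_{\bj'}$ commutes with $H_{\bj'}$. It therefore cuts out a direct summand of the spectral sequence $H^a(H_{\bj'},\cH^c)\Rightarrow H^{a+c}(\Gamma_{\bj'},k)$. This gives
\[
\dim(e_{\bj'}\cH^b)^{H_{\bj'}}\le\dim H^b(\Gamma_{\bj'},k)+\sum_{c<b}\dim H^{b-c+1}(H_{\bj'},e_{\bj'}\cH^c).
\]
The first term on the right is small by Theorem \ref{hecke}, and $w(\bj')\le|\gn|^{Nb}$. By \eqref{finitegroup} and the inductive hypothesis, the product of $w(\bj')$ with the term indexed by $c$ is at most $|\gn|^{Nc}$ times a small quantity.
\end{proof}

Taking $b=d$ and $\bj=0$ gives the bound for $\dim H_d(X(\gn),k)$ in Theorem \ref{main}.

\subsection{Torsion}

Let $\Theta$ be the torsion subgroup of $H_d(X(\gn),\Z[1/|\gn|])$. We have just bounded its number of generators. The next lemma therefore completes the proof of Theorem \ref{main}.

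\begin{lemma}
The logarithm of the exponent of $\Theta$ is small.
\end{lemma}

\begin{proof}
Take all $j_v=d$, and write $H=H_\bj$ and $\mathrm N_H=\sum_{h\in H}h$. Let $\nu$ be the order of $H_d(\Gamma_\bj,\Z)_\tors$. By Theorem \ref{hecke}, $\log\nu$ is small. The action of $\mathrm N_H$ on $H_d(\Gamma(\gn),\Z)$ factors through $H_d(\Gamma_\bj,\Z)$, so $\nu\mathrm N_H$ kills $\Theta$.

Fix $\ell\nmid|\gn|$, and let $\Theta_\ell^\vee$ be the Pontryagin dual of the $\ell$-part of $\Theta$. It is a quotient of $H^d(\Gamma(\gn),\Z/\ell^a)$ for large $a$. By Proposition \ref{rank} it is killed by every $e_{v,d+1}$. Let $\cO$ be the ring of integers in a large finite extension of $\Q_\ell$. Let $I\subset\cO[G_\gn]$ be the two-sided ideal generated by $\mathrm N_H$ and the $e_{v,d+1}$. Then $\nu I$ kills $\Theta_\ell^\vee\otimes\cO$.

Let $\sigma$ be an irreducible representation of $G_\gn$ in characteristic zero. By the last assertion of Lemma \ref{derivative}, one of the generators $\alpha$ of $I$ is nonzero on $\sigma$.

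If $\ell\nmid|G_\gn|$, then $\cO[G_\gn]$ is a product of matrix algebras and the generators are unit multiples of idempotents. Hence $I$ is the unit ideal.

In general, $\sum_gg\alpha g^{-1}\in I$ acts on $\sigma$ by the scalar $n_\sigma=|G_\gn|\,\mathrm{tr}\,\sigma(\alpha)/\dim\sigma$. This is a positive integer, at most $|G_\gn|^2$. If $1_\sigma$ is the central idempotent of $\sigma$, then $|G_\gn|1_\sigma$ is integral, and so $|G_\gn|n_\sigma1_\sigma\in I$. Summing over $\sigma$, we see that $I$ contains a power of $\ell$ that is at most $|G_\gn|^3$.

There are $O(\log|G_\gn|)$ primes dividing $|G_\gn|$. So the logarithm of the exponent of $\Theta$ is at most $\log\nu+O((\log|G_\gn|)^2)$.
\end{proof}

\section{Bounds for orbits of definite unitary groups}\label{orbits}

This section proves Proposition \ref{cover}. Recall that $T$ is totally definite of dimension $j\le N$, that $\Delta$ is a cocompact lattice in $SL_j(\Q_p)$, and that $\Omega=(L_T/\gn L_T)^r$. If $j\le1$ then $\Omega$ is small, so we assume $j\ge2$. We first find a set of elements of $\Delta$ whose differences usually have large rank.

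\begin{lemma}\label{code}
For each $m\ge1$ there is a nonempty finite set $B\subset\Delta$, with $\|\delta\|\ll p^{2m}$ for $\delta\in B$, that has the following property. For each integer $u\ge0$, the proportion of pairs $(\delta,\delta')\in B^2$ with $\dim_E\ker(\delta-\delta')\ge2u$ is $O(p^{-mu^2})$.
\end{lemma}

\begin{proof}
Let $\KK=SL_j(\Z_p)$ and $h=\lfloor j/2\rfloor$. Put
\[
\tau=\mathrm{diag}(p^{-2m}I_h,\ I_{j-2h},\ p^{2m}I_h).
\]
The set $\Delta\backslash SL_j(\Q_p)/\KK$ is finite. So for some $g_0$ in a fixed finite set, the set
\[
B=\{\delta\in\Delta:\delta g_0\in\KK\tau\KK\}
\]
satisfies $|B|\gg|\KK\tau\KK/\KK|=|\KK\backslash\KK\tau\KK|$. As $\Delta$ is discrete, the maps $\delta\mapsto\delta g_0\KK$ and $\delta\mapsto\KK\delta g_0$ have bounded fibres. Hence, for uniformly random $\delta\in B$, the distribution of each of these cosets is at most a constant times the uniform one.

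Write $\delta g_0=g_1\tau g_2$ with $g_1,g_2\in\KK$. Then $p^{2m}\delta g_0\equiv PQ\pmod{p^{2m}}$, where $P$ consists of the first $h$ columns of $g_1$ and $Q$ of the first $h$ rows of $g_2$. With the same notation for $\delta'$,
\begin{equation}\label{factor}
p^{2m}(\delta-\delta')g_0\equiv\begin{pmatrix}P&P'\end{pmatrix}\begin{pmatrix}Q\\-Q'\end{pmatrix}\pmod{p^{2m}}.
\end{equation}
Each factor on the right has $2h$ elementary divisors. Let $u_1$ and $u_2$ be the numbers of these that are divisible by $p^m$. On some subspace of dimension at least $2h-u_1-u_2$, the product multiplies the norm of every nonzero vector by more than $p^{-2m}$. The left side of \eqref{factor} is injective on this subspace. So $\dim\ker(\delta-\delta')\le1+u_1+u_2$. If this dimension is at least $2u$, then $u_1\ge u$ or $u_2\ge u$.

If $u_1\ge u$, the column spans of $P$ and $P'$ in $(\Z/p^m)^j$ contain a common free summand of rank $u$. These spans depend only on $\delta g_0\KK$ and $\delta'g_0\KK$. A fixed free summand of rank $h$ contains $O(p^{mu(h-u)})$ free summands of rank $u$. Each of these lies in a uniformly random free summand of rank $h$ with probability $O(p^{-mu(j-h)})$. Since $j\ge2h$, the event $u_1\ge u$ has probability $O(p^{-mu^2})$. The same argument with rows applies to $u_2$.
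\end{proof}

Put $\theta=N^{-2/3}$, and choose $m\ge1$ with $p^m\asymp|\gn|^\theta$. Let $\mathcal P$ be the operator $|B|^{-2}\sum_{\delta,\delta'\in B}\delta^{-1}\delta'$ on $\ell^2(\Omega)$. It is symmetric, positive semidefinite and stochastic.

\begin{lemma}\label{trace}
The trace of $\mathcal P$ is small.
\end{lemma}

\begin{proof}
The trace is the average over pairs $(\delta,\delta')$ of the number of $x\in\Omega$ with $\delta x=\delta'x$. Let $f=[F:\Q]$. By the finiteness of the class group and the unit theorem, there is a generator $c\in\cO_F$ of an ideal $q^{2m+O(1)}$ such that $c\delta L_T\subset L_T$ for all $\delta\in B$ and all conjugates of $c$ are $O(p^{2m/f})$.

As $T$ is definite, $\alpha=c(\delta-\delta')$ is an endomorphism of $L_T\simeq\Z^{2jf}$ with entries $O(p^{2m/f})$. The torsion of its cokernel has order at most that of any nonzero minor of maximal size, which is $O(p^{4mj})$. Put $\kappa=\dim_E\ker(\delta-\delta')$. The kernel and cokernel of $\alpha$ on $L_T/\gn L_T$ have the same order, which is therefore $O(p^{4mj}|\gn|^{2\kappa})$. Since $c$ is a unit modulo $\gn$, Lemma \ref{code} gives
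\[
\mathrm{tr}\,\mathcal P\ll p^{4mjr}\sum_{0\le u\le j}|\gn|^{2r(2u+1)}p^{-mu^2}\ll|\gn|^{4rN\theta+2r+4r^2/\theta}.
\]
Here we used $4ru-\theta u^2\le4r^2/\theta$. The exponent is $O_r(N^{2/3})$.
\end{proof}

To pass from the trace to a covering, we use an argument of the kind that Arora, Barak and Steurer \cite{ABS} used to relate the number of large eigenvalues of a graph to the expansion of its small sets.

\begin{proof}[Proof of Proposition \ref{cover}]
Let $t=\lceil N^{1/3}\rceil$. For $x\in\Omega$, put $\varphi_x=\mathcal P^t1_x$. Its support is $(B^{-1}B)^tx$. The numbers $a_i=\langle\mathcal P^i1_x,1_x\rangle$ are the moments of a probability measure on $[0,1]$. This measure has mass at least $1/|\Omega|$ at the point $1$, because $\mathcal P$ fixes the constants. By H\"older's inequality,
\[
\frac{\langle\mathcal P\varphi_x,\varphi_x\rangle}{\langle\varphi_x,\varphi_x\rangle}=\frac{a_{2t+1}}{a_{2t}}\ge a_{2t}^{1/2t}\ge|\Omega|^{-1/2t}.
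\]
Let $\Sigma_0$ be a maximal set of points $y$ for which the $\varphi_y$ have disjoint supports. These functions are orthogonal and $\mathcal P$ is positive semidefinite. So the sum of their Rayleigh quotients is at most $\mathrm{tr}\,\mathcal P$. Hence
\[
|\Sigma_0|\le|\Omega|^{1/2t}\,\mathrm{tr}\,\mathcal P\le|\gn|^{rN^{2/3}}\,\mathrm{tr}\,\mathcal P,
\]
which is small by Lemma \ref{trace}.

By maximality, the support of any $\varphi_x$ meets the support of some $\varphi_y$ with $y\in\Sigma_0$. So $x=\delta^{-1}y$, where $\delta$ is a product of $4t$ elements of $B\cup B^{-1}$. Then $\|\delta\|\ll p^{8tm}\ll|\gn|^{16N^{-1/3}}$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABFG} M. Ab\'ert, N. Bergeron, M. Fr\k{a}czyk, D. Gaboriau, \emph{On homology torsion growth}, arXiv:2106.13051.

\bibitem{ABS} S. Arora, B. Barak, D. Steurer, \emph{Subexponential algorithms for unique games and related problems}, J. ACM 62 (2015).

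\bibitem{BMM} N. Bergeron, J. Millson, C. Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).

\bibitem{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

\bibitem{Be} V. Berkovich, \emph{Vanishing cycles for formal schemes II}, Invent. Math. 125 (1996).

\bibitem{BM} B. Bhatt, A. Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).

\bibitem{Bo1} P. Boyer, \emph{Groupe mirabolique, stratification de Newton raffin\'ee et cohomologie des espaces de Lubin--Tate}, Bull. Soc. Math. France 148 (2020).

\bibitem{Bo2} P. Boyer, \emph{La cohomologie des espaces de Lubin--Tate est libre}, Duke Math. J. 172 (2023).

\bibitem{CE} F. Calegari, M. Emerton, \emph{Completed cohomology: a survey}, in Non-abelian fundamental groups and Iwasawa theory, Cambridge Univ. Press, 2012.

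\bibitem{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem{CM} M. Cossutta, S. Marshall, \emph{Theta lifting and cohomology growth in $p$-adic towers}, Int. Math. Res. Not. (2013).

\bibitem{DG} R. Dalal, M. Gerbelli-Gauthier, \emph{Statistics of cohomological automorphic representations on unitary groups via the endoscopic classification}, arXiv:2212.12138.

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem{Dr} V. Drinfeld, \emph{Elliptic modules}, Math. USSR Sb. 23 (1974).

\bibitem{GH} S. Gurevich, R. Howe, \emph{Rank and duality in representation theory}, Jpn. J. Math. 15 (2020).

\bibitem{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem{Ko} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

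\bibitem{MS} S. Marshall, S. W. Shin, \emph{Endoscopy and cohomology of $U(n,1)$}, arXiv preprint, 2018.

\bibitem{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).

\bibitem{SX} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem{SW} P. Scholze, J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).

\bibitem{Ve} T. N. Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compos. Math. 125 (2001).

\end{thebibliography}

\end{document}
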